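\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\boldsymbol E}
\newcommand{\f}{\boldsymbol f}
\newcommand{\g}{\boldsymbol g}
\newcommand{\h}{\boldsymbol h}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\house}[1]{\overline{\lvert #1\rvert}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{tr.deg}

\title{Mahler's method and values of modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

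\begin{document}

\begin{abstract}
We extend Mahler's method to linear systems whose coefficients are rational functions of $z$ and of the Eisenstein series $E_2,E_4,E_6$. The resulting theorem contains both Nishioka's theorem and Nesterenko's theorem at algebraic points, and hence the Mahler--Manin theorem. We deduce that, for every algebraic $\alpha$ with $0<|\alpha|<1$, the numbers $E_2(\alpha),E_4(\alpha),E_6(\alpha)$ are algebraically independent over the field generated by the values at $\alpha$ of all $q$-Mahler functions. For instance, $\sum b^{-n^2}$ is algebraically independent of every irrational number that is automatic in base $b$, and no finite automaton generates the base-$b$ expansion of $\sum\sigma_1(n)b^{-n}$. The proof is elementary. It rests on splitting modular forms along arithmetic progressions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

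\section{Introduction}

Two families of power series with the unit circle as a natural boundary have a general transcendence theory. One consists of the Mahler functions, which include the generating series of automatic sequences. The other consists of the modular forms. Their histories are linked: in 1969, Mahler \cite{Ma69a} asked for extensions of his method that would reach theta series and the modular invariant $J$. The transcendence of their values at algebraic points was eventually proved in 1996 by other means, in the work of Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP} and of Nesterenko \cite{Ne96}. The two theories have remained separate. One expects their values to be unrelated, but to our knowledge even the algebraic independence of
$$
\sum_{n\ge0}2^{-2^n}\qquad\text{and}\qquad\sum_{n\ge0}2^{-n^2}
$$
has been open. The purpose of this paper is to treat both families at once.

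Let $\Q\subset\C$ be the field of algebraic numbers and let $\D^\star$ be the punctured open unit disc. Given an integer $q\ge2$, a series $f\in\Q[[z]]$ is a \emph{$q$-Mahler function} if
$$
p_0(z)f(z)+p_1(z)f(z^q)+\cdots+p_m(z)f(z^{q^m})=0
$$
for some $p_0,\dots,p_m\in\Q[z]$, not all zero. Such a series is meromorphic in the unit disc. For $\alpha\in\Q\cap\D^\star$, let $\mathbf M_{q,\alpha}$ be the set of values at $\alpha$ of the $q$-Mahler functions that have no pole there. The field it generates has infinite transcendence degree. Writing $\sigma_k(n)=\sum_{d\mid n}d^k$, we set
\begin{gather*}
E_2(z)=1-24\sum_{n\ge1}\sigma_1(n)z^n,\qquad E_4(z)=1+240\sum_{n\ge1}\sigma_3(n)z^n,\\
E_6(z)=1-504\sum_{n\ge1}\sigma_5(n)z^n,
\end{gather*}
and $\E=(E_2,E_4,E_6)$.

\begin{thm}\label{thm:main}
Let $q\ge2$ be an integer and let $\alpha,\beta\in\Q\cap\D^\star$ be multiplicatively dependent, for instance equal. Then $E_2(\beta)$, $E_4(\beta)$, $E_6(\beta)$ are algebraically independent over the field generated by $\mathbf M_{q,\alpha}$.
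\end{thm}

With $\Q$ in place of $\mathbf M_{q,\alpha}$, this is Nesterenko's theorem at the point $\beta$. On the other side, Adamczewski and Faverjon \cite{AF,AF26} have shown that the algebra generated by all Mahler values is the tensor product of the algebras $\mathbf M_{q,\alpha}$, with $q$ and $\alpha$ taken up to multiplicative dependence. Theorem \ref{thm:main} shows that each factor is independent of the modular values at its own point.

Each of the existing methods meets an obstacle here.

\begin{itemize}
\item[(i)] Nesterenko differentiates his auxiliary function an unbounded number of times. A Mahler function that is not rational satisfies no algebraic differential equation \cite{ADH}, so every differentiation brings in new transcendental functions.

\item[(ii)] Mahler's method replaces $\alpha$ by $\alpha^{q^k}$. The number $J(\alpha^{q^k})$ is algebraic over $\Q(J(\alpha))$, but the degree of the modular equation grows like $q^k$, as fast as the logarithmic height of the point. This is too fast for the known results on implicit Mahler equations, such as \cite{Ni82}.

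\item[(iii)] The proof in \cite{BDGP} compensates for this growth by using all the points $\alpha^n$. A $q$-Mahler equation gives no information on most of them.
\end{itemize}

We avoid these obstacles by moving the argument of a modular form by \emph{roots of unity}. This leads to Theorem \ref{thm:systems}, which allows modular forms in the coefficients of a Mahler system.

Our result falls short of the full independence statement that one expects. It concerns one integer $q$ at a time, and it requires $\alpha$ and $\beta$ to be multiplicatively dependent. We do not know how to remove either restriction. Unlike Nesterenko's theorem, it also says nothing about transcendental points.

\subsection*{Organization of the paper}
Section \ref{sec:results} states the general results, Theorems \ref{thm:systems} and \ref{thm:functions}, and explains the method. Notation is fixed in Section \ref{sec:notation}. Sections \ref{sec:modular} and \ref{sec:mahler} contain the estimates we need for modular forms and for Mahler systems. Theorem \ref{thm:systems} is proved in Section \ref{sec:proof}, Theorem \ref{thm:functions} in Section \ref{sec:functions}, and Theorem \ref{thm:main} in Section \ref{sec:final}. Appendix \ref{app} gives the consequences for automatic numbers.

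\section{Mahler systems with modular coefficients}\label{sec:results}

We consider vectors $\f=(f_1,\dots,f_m)^{\top}\in\Q[[z]]^m$ such that
\begin{equation}\label{eq:system}
\f(z^q)=A(z)\f(z),\qquad A\in{\rm GL}_m\bigl(\Q(z,E_2,E_4,E_6)\bigr).
\end{equation}
The classical Mahler systems are those with $A\in{\rm GL}_m(\Q(z))$. The series
$$
\prod_{j\ge0}\prod_{n\ge1}\bigl(1-z^{nq^j}\bigr)^{24}\qquad\text{and}\qquad\sum_{j\ge0}\bigl(E_4(z^{q^j})-1\bigr)
$$
are coordinates of solutions of systems with modular coefficients. By Lemma \ref{lem:growth} below, any solution of \eqref{eq:system} is meromorphic in the unit disc.

\begin{defi}
A point $\alpha\in\D^\star$ is \emph{regular} for \eqref{eq:system} if $A$ is holomorphic and invertible at $\alpha^{q^j}$ for every $j\ge0$.
\end{defi}

Iterating \eqref{eq:system} shows that $\f$ is holomorphic at every regular point.

\subsection{The transcendence degree of the values}

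\begin{thm}\label{thm:systems}
Let $\f\in\Q[[z]]^m$ satisfy \eqref{eq:system}, and let $\alpha\in\Q\cap\D^\star$ be a regular point. Then
$$
\trdeg_{\Q}\bigl(\E(\alpha),\f(\alpha)\bigr)=\trdeg_{\Q(z)}\bigl(\E(z),\f(z)\bigr).
$$
\end{thm}

Two special cases were known.

\subsubsection*{The trivial system}
For $\f=1$, the theorem says that $E_2(\alpha),E_4(\alpha),E_6(\alpha)$ are algebraically independent. This is due to Nesterenko \cite{Ne96}, and it implies the transcendence of $J(\alpha)$ proved in \cite{BDGP}. We use neither result, and we use no elimination theory or criterion for algebraic independence.

\subsubsection*{Rational coefficients}
For $A\in{\rm GL}_m(\Q(z))$, Ku.\ Nishioka \cite{Ni90} proved that
$$\trdeg_{\Q}\f(\alpha)=\trdeg_{\Q(z)}\f(z).$$
Her theorem was refined to a lifting theorem in \cite{Ph15,AF17} and extended to several variables in \cite{AF}. It follows from Theorems \ref{thm:systems} and \ref{thm:functions}. Philippon's $K$-functions \cite{Ph98} place Mahler functions and Eisenstein series in a common formalism, but as far as we know this has not produced a statement involving both.

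\subsection{The functional purity theorem}
For classical systems, the right-hand side in Theorem \ref{thm:systems} splits.

\begin{thm}\label{thm:functions}
Let $\f\in\Q[[z]]^m$ satisfy \eqref{eq:system} with $A\in{\rm GL}_m(\Q(z))$. Then
$$
\trdeg_{\Q(z)}\bigl(\E(z),\f(z)\bigr)=3+\trdeg_{\Q(z)}\f(z).
$$
\end{thm}

For $m=1$ this follows from the hypertranscendence theorem of \cite{ADH}. We give a direct proof for all $m$.

\subsection{Main new ingredient}
Let $L=q^k$. Every power series is the sum of its $L$ \emph{sections}, obtained by keeping the exponents in one residue class modulo $L$. Up to a power of $z$, each section is a series in $z^L$. A relation at $\alpha$ therefore becomes a relation of the same degree at the very small point $\alpha^L$, between series that still have small coefficients.

For an arbitrary series this gains nothing, because the sections may be algebraically independent. For Mahler functions, the system reduces everything to the $m$ series $f_i(z^L)$. For modular forms the sections are numerous, but they are all quasimodular of level $L^3$. The polynomials of degree $D$ in them thus span a space of dimension only $(LD)^{O(1)}$. It follows that, for some $D\le(\log L)^{O(1)}$, the multiples of a given relation fill almost all of this space. Siegel's lemma then gives a nonzero series in $z^L$ that vanishes at $\alpha$ and whose relevant coefficients have size at most $e^{\varepsilon L}$. This is impossible, since its first nonzero term dominates the others.

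Several tools used along the way are classical. Sections are the Cartier operators of automata theory. The comparison of Hilbert functions goes back to Siegel and Shidlovskii, and it also appears in \cite{AF}. Playing zeros at algebraic points against the first Taylor coefficient at the origin is a feature of \cite{BDGP}. The infinite product in Lemma \ref{lem:growth} comes from Dumas \cite{Du93}, and Wronskians of vector-valued modular forms are used as in \cite{Mas07}.

\section{Notation}\label{sec:notation}

We write $z=e^{2\pi i\tau}$ with $\operatorname{Im}\tau>0$, and $\partial=z\,d/dz$. We let $\phi$ be the endomorphism $h(z)\mapsto h(z^q)$ of $\C((z))$, and $\ord$ the order of vanishing at $z=0$. For $\mu\in\N^m$ we set $|\mu|=\mu_1+\dots+\mu_m$ and $\f^\mu=f_1^{\mu_1}\cdots f_m^{\mu_m}$.

Let $K\subset\C$ be a number field of degree $d$, with ring of integers $\OK$. The \emph{house} $\house\xi$ of $\xi\in K$ is the largest modulus of its conjugates. For $h=\sum h_nz^n\in K[[z]]$ and an integer $M\ge2$, set
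$$
\|h\|_M=\max_{\iota:K\to\C}\ \sum_{n\ge0}|\iota(h_n)|\,(1-1/M)^n .
$$
This norm is submultiplicative, and $\|\phi h\|_M\le\|h\|_M$. Since $(1-1/M)^M\ge1/4$, we have
\begin{equation}\label{eq:cauchy}
\house{h_n}\le4\|h\|_M\qquad(n\le M).
\end{equation}

We use three standard facts.

\emph{Cramer's rule.} If a matrix over an integral domain has more rows than columns, then its rows satisfy a nontrivial linear relation whose nonzero coefficients are minors up to sign. The empty minor is $1$.

\emph{Siegel's lemma.} Consider $u$ homogeneous linear equations in $U\ge\max(1,2du)$ unknowns, with coefficients in $\OK$ of house at most $X\ge1$. They have a nonzero solution in $\Z^U$ with entries bounded by $(c_KUX)^{2du/U}$, where $c_K$ depends only on $K$.

\emph{Descent.} Given a linear relation over $\C$ between series in $\Q[[z]]$, we may apply any $\Q$-linear map $\C\to\Q$ to its coefficients. Hence algebraic independence and integral dependence of such series are the same over $\Q$ and over $\C$.

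\section{A zero estimate for quasimodular forms}\label{sec:modular}

We refer to \cite{Za08} for the basic facts on modular forms. Given $N\ge1$, consider the series
\begin{equation}\label{eq:generators}
E_k(\zeta z^t),\qquad k\in\{2,4,6\},\quad\zeta^N=1,\quad t\mid N.
\end{equation}
Let $\cQ(N,D)$ be the $\C$-span of the products of at most $D$ of them, and set
$$
\cP(N,D,n)=\sum_{i=0}^nz^i\cQ(N,D).
$$
Let $\cF_N$ be the field generated over $\C$ by the series \eqref{eq:generators}. We put $\cF=\bigcup_N\cF_N$ and $\cK=\cF(z)$. Both $\cF$ and $\cK$ are stable under $\phi$.

Let $\Gamma=\Gamma(N^3)$, a normal subgroup of ${\rm SL}_2(\Z)$ of index at most $N^9$. Let $\mathbf Q_w$ be the span of the functions $gE_2^j$ with $g\in M_k(\Gamma)$ and $k+2j\le w$. If $\zeta=e^{2\pi ib/N}$, then $E_k(\zeta z^t)$ is obtained from $E_k$ by the substitution $\tau\mapsto(tN\tau+b)/N$, whose determinant divides $N^3$. Hence $E_k(\zeta z^t)\in M_k(\Gamma)$ for $k=4,6$, and $tE_2(\zeta z^t)-E_2(z)\in M_2(\Gamma)$. The Serre derivative and the valence formula then give
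\begin{equation}\label{eq:Qw}
\cQ(N,D)\subset\mathbf Q_{6D},\qquad\partial\mathbf Q_w\subset\mathbf Q_{w+2},\qquad\dim\mathbf Q_w\le(w+1)^2(1+wN^9).
\end{equation}
For $\gamma=\left(\begin{smallmatrix}*&*\\c&c'\end{smallmatrix}\right)\in{\rm SL}_2(\Z)$ we have $E_2\circ\gamma=(c\tau+c')^2E_2+\frac{6c}{\pi i}(c\tau+c')$, where $E_2$ is viewed as a function of $\tau$. Since $\Gamma$ is normal, it follows that
\begin{equation}\label{eq:transform}
a\circ\gamma\in\mathbf Q_w+\tau\mathbf Q_w+\dots+\tau^w\mathbf Q_w\qquad(a\in\mathbf Q_w).
\end{equation}

\begin{lem}\label{lem:basic}
The following properties hold.
\begin{itemize}
\item[(a)] The series \eqref{eq:generators} are integral over $\Q[\E]$. In particular, $\E(\alpha^t)$ is algebraic over $\Q(\E(\alpha))$ for all $\alpha\in\D^\star$ and $t\ge1$.
\item[(b)] The element $z$ is transcendental over $\cF$, and $\trdeg_\C\cK=4$.
\item[(c)] If $u\in\Q(z,\E)$ is holomorphic at $\alpha\in\Q\cap\D^\star$, then $u(\alpha)\in\Q(\E(\alpha))$.
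\end{itemize}
\end{lem}

\begin{proof}
A form $g\in M_k(\Gamma)$ is a root of $\prod_\gamma(X-g|_k\gamma)\in\C[E_4,E_6][X]$, where $\gamma$ runs over $\Gamma\backslash{\rm SL}_2(\Z)$. This gives (a) by descent. Assertion (b) follows from (a) and from Mahler's theorem \cite{Ma69b} that $z,E_2,E_4,E_6$ are algebraically independent over $\C$. For (c), Ramanujan's equations show that $\Q[z,\E]$ is stable under $\partial$, so l'H\^opital's rule applies.
\end{proof}

The next lemma is a weak form of Nesterenko's multiplicity estimate \cite{Ne96}, with the dependence on the level made explicit. A polynomial bound is all we need, and it has a short proof.

\begin{lem}\label{lem:zero1}
There is an absolute constant $c_0$ such that, for all $N,D,n\ge1$, every nonzero series $P\in\cP(N,D,n)$ satisfies $\ord P\le(2NDn)^{c_0}$. In particular, $\dim\cQ(N,D)\le1+(2ND)^{c_0}$.
\end{lem}

\begin{proof}
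We first bound the order of a nonzero $a\in\mathbf Q_w\cap\C[[z]]$. Let $u_1=a,u_2,\dots,u_r$ be a basis of the span of the functions $a\circ\gamma$, $\gamma\in{\rm SL}_2(\Z)$. By \eqref{eq:transform}, we have $r\le(w+1)\dim\mathbf Q_w$. Let $W\ne0$ be the Wronskian of this basis with respect to $\tau$. The chain rule gives
$$
W\circ\gamma=\chi(\gamma)(c\tau+c')^{r(r-1)}W,
$$
where $\chi(\gamma)$ is the determinant of $\gamma$ acting on the span. As $\chi$ is a character of ${\rm SL}_2(\Z)$, we have $\chi^{12}=1$. Let $y=\operatorname{Im}\tau$ tend to infinity, with $\operatorname{Re}\tau$ bounded. The $u_i$ and their derivatives are $O(y^w)$, while $a$ and its derivatives are $O(e^{-2\pi y\ord a})$. So $W^{12}$ is a nonzero modular form of level one and weight $12r(r-1)$, vanishing at infinity to order at least $12\ord a$. The valence formula yields
\begin{equation}\label{eq:orda}
\ord a\le r^2\le\bigl((w+1)\dim\mathbf Q_w\bigr)^2 .
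\end{equation}

Now write $P=\sum_{i\in I}z^ia_i$, with $I\subset\{0,\dots,n\}$, $a_i\in\cQ(N,D)$ and the $z^ia_i$ linearly independent over $\C$. Their Wronskian with respect to $\partial$ is nonzero and equals
$$
z^{\sum_{i\in I}i}\,a,\qquad a=\det\bigl((\partial+i)^ja_i\bigr)_{i\in I,\ 0\le j<|I|}\in\mathbf Q_{(n+1)(6D+2n)}.
$$
The Wronskian is unchanged if one of the $z^ia_i$ is replaced by $P$, and $\partial$ does not decrease orders. Hence $\ord P\le n(n+1)+\ord a$, and we conclude by \eqref{eq:Qw} and \eqref{eq:orda}.

The last assertion holds because a space of power series whose nonzero elements have order at most $M$ has dimension at most $M+1$.
\end{proof}

\section{Two estimates for Mahler systems}\label{sec:mahler}

Fix a solution $\f$ of \eqref{eq:system}. Clearing denominators in $A$ and in $A^{-1}$, we write
\begin{equation}\label{eq:cleared}
a\,\phi\f=B\f,\qquad b\,\f=C\,\phi\f,
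\end{equation}
where $a\ne0$, $b\ne0$ and the entries of the matrices $B$ and $C$ lie in $\OK[z,\E]$ for some number field $K$. Let $\delta_0\ge1$ bound their total degrees as polynomials in $z,E_2,E_4,E_6$. In this section, implied constants depend only on these data and on $\f$.

\begin{lem}\label{lem:growth}
After a finite extension of $K$, there is a series $\Pi\in1+zK[[z]]$ such that $g_0=\Pi$ and $g_i=\Pi f_i$, $1\le i\le m$, lie in $K[[z]]$ and have the following properties for every $M\ge2$.
\begin{itemize}
\item[(a)] $\log\|g_i\|_M\le O(\log^2M)$.
\item[(b)] The coefficients of index at most $M$ of the $g_i$ have a common denominator $\Delta_M\le M^{O(1)}$.
\end{itemize}
\end{lem}

\begin{proof}
Write $b=b_0z^\nu u$ with $b_0\in\OK$ and $u(0)=1$, and set $\Pi=\prod_{j\ge0}\phi^ju$. Then $\Pi=u\,\phi\Pi$. Hence $\g=(g_0,\dots,g_m)^\top=\sum\g_nz^n$ satisfies
$$
b_0z^\nu\g=\widehat C\,\phi\g,\qquad\widehat C=\begin{pmatrix}b&0\\0&C\end{pmatrix}=\sum_{n\ge0}\widehat C_nz^n .
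$$
The entries of $\widehat C_n$ lie in $\OK$ and have house at most $(n+2)^{O(1)}$. Comparing coefficients gives
$$
b_0\,\g_n=\sum_{qj\le n+\nu}\widehat C_{n+\nu-qj}\,\g_j .
$$
When $n>3\nu$, only indices $j\le2n/3$ occur on the right. Enlarge $K$ so that it contains the entries of $\g_0,\dots,\g_{3\nu}$. Then $\g_n$ is reached from these vectors in $O(\log(n+2))$ rounds of the recurrence. Each round multiplies denominators by a fixed integer and houses by at most $(n+2)^{O(1)}$. This proves (b), and bounds the houses of the entries of $\g_n$ by $\exp(O(\log^2(n+2)))$. Summing against $(1-1/M)^n$ gives (a).
\end{proof}

\begin{lem}\label{lem:zero2}
Let $k\ge0$, $L=q^k$, $D,n\ge1$ and $\rho=\binom{D+m}m$. If the series
$$
P=\sum_{|\mu|\le D}p_\mu(z)\,\f(z^L)^\mu,\qquad p_\mu\in\cP(L,D,n),
$$
is nonzero, then $\log(1+\ord P)=O(k+\rho+\log n)$.
\end{lem}

\begin{proof}
Set $N=q^{k+\rho}$. For $0\le j\le\rho$, iterating \eqref{eq:cleared} gives
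$$
a^{[j]}\,\phi^{k+j}\f=B^{[j]}\,\phi^k\f,\qquad a^{[j]}=\prod_{i<j}\phi^{k+i}a,\quad B^{[j]}=\phi^{k+j-1}B\cdots\phi^kB .
$$
The series $a^{[j]}$ and the entries of $B^{[j]}$ lie in $\cP(N,\delta_0\rho,\delta_0N)$. Therefore $(a^{[j]})^D\phi^jP$ is a linear combination of the $\rho$ series $\f(z^L)^\mu$ with coefficients in $\cP(N,D',n')$, where
$$
D'=D+\delta_0\rho D,\qquad n'=nq^\rho+\delta_0ND .
$$
There are $\rho+1$ values of $j$. By Cramer's rule, we obtain an equation
$$
\sum_{j=0}^\rho r_j\,\phi^jP=0,\qquad r_j\in\cP\bigl(N,(\rho+1)D',(\rho+1)n'\bigr),
$$
in which the $r_j$ are not all zero. Two of its nonzero terms, say with indices $i<j$, must have the same order. Then
$$\ord P\le(q^j-q^i)\ord P\le\ord r_i,$$
and Lemma \ref{lem:zero1} gives the result.
\end{proof}

\section{Proof of Theorem \ref{thm:systems}}\label{sec:proof}

Let $s=\trdeg_{\Q(z,\E)}\f$, and number the coordinates so that $f_1,\dots,f_s$ are algebraically independent over $\Q(z,\E)$. The right-hand side in Theorem \ref{thm:systems} is $3+s$. The left-hand side is at most $3+s$, since a functional relation with coefficients in $\Q[z]$ can be divided by a power of $z-\alpha$ so as to remain nontrivial at $\alpha$. We assume from now on that
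\begin{equation}\label{eq:assume}
\trdeg_{\Q}\bigl(\E(\alpha),\f(\alpha)\bigr)<3+s
\end{equation}
and derive a contradiction.

By Lemma \ref{lem:basic} and the regularity of $\alpha$, the numbers $\E(\alpha^{q^j})$ and $\f(\alpha^{q^j})$ are algebraic over $\Q(\E(\alpha),\f(\alpha))$. So \eqref{eq:assume} persists when $\alpha$ is replaced by $\alpha^{q^j}$. We may therefore assume that $\alpha$ lies in the disc of convergence of $\f$ and that
\begin{equation}\label{eq:nonzero}
a(\alpha^{q^j})\ne0\qquad(j\ge0).
\end{equation}
We take $K$ as in Lemma \ref{lem:growth} and containing $\alpha$. Let $d$ be its degree and let $\omega\ge1$ be a denominator of $\alpha$.

In what follows $k$ is a large integer and $L=q^k$. Implied constants depend on the system, on $\f$ and on $\alpha$, but never on $k$.

\subsection{Sections and monomials}
A \emph{section} is a series obtained from one of the $E_\kappa(z^t)$, with $\kappa\in\{2,4,6\}$ and $t\mid L$, by keeping only the exponents in one residue class $e$ modulo $L$. It has integer coefficients. It also lies in $\cQ(L,1)$, since it equals
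$$
\frac1L\sum_{\zeta^L=1}\zeta^{-e}E_\kappa(\zeta^tz^t).
$$
Each $E_\kappa(z^t)$ is a sum of $L$ sections.

Set $F_i(z)=f_i(z^L)$ for $1\le i\le s$. A \emph{monomial of degree at most $D$} is a product of at most $D$ sections and at most $D$ of the series $F_i$, repetitions being allowed. Let $V(D)$ be the $K$-span of these monomials and set $R(D)=\dim_KV(D)$. We have $V(D)V(D')\subset V(D+D')$, and all these series converge at $\alpha$.

\begin{lem}\label{lem:monomials}
Let $D\ge1$ and let $h$ be a monomial of degree at most $D$.
\begin{itemize}
\item[(a)] We have $h\in z^eK[[z^L]]$ for some $e$ with $0\le e<L$.
\item[(b)] The series $z,F_1,\dots,F_s$ are algebraically independent over $\cF$.
\item[(c)] $R(D)\le(2LD)^{O(1)}$.
\item[(d)] For $M\ge2$, the series $\tilde h=\Pi(z^L)^Dh$ satisfies $\log\|\tilde h\|_M\le O(D\log^2M)$, and the coefficients of index at most $M$ of $\Delta_M^D\tilde h$ lie in $\OK$.
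\end{itemize}
\end{lem}

\begin{proof}
Assertion (a) is clear. By descent, $z,\E,f_1,\dots,f_s$ are algebraically independent over $\C$. So are their images under $\phi^k$. The images of $z$ and $\E$ form a transcendence basis of $\cK$ by Lemma \ref{lem:basic}, and (b) follows. For (c), we have $R(D)\le(D+1)^s\dim\cQ(L,D)$, and Lemma \ref{lem:zero1} applies. Finally, $\tilde h$ is a product of $D$ series $g_i(z^L)$ and of at most $D$ sections. The coefficient of $z^n$ in a section is an integer of size $O((n+1)^6)$, so (d) follows from Lemma \ref{lem:growth}.
\end{proof}

We say that an element of $V(D)$ has \emph{size at most $S$} if it is a linear combination of monomials of degree at most $D$, with coefficients in $\OK$ whose houses add up to at most $S$. Sizes add under addition and multiply under multiplication.

\subsection{The relation at level $L$}

\begin{lem}\label{lem:relation}
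For every $k\ge1$ there are an integer $\delta$ with $1\le\delta=O(k)$ and a nonzero series $G\in V(\delta)$, of size $e^{O(L)}$, such that $G(\alpha)=0$.
\end{lem}

\begin{proof}
Suppose first that $E_2(\alpha),E_4(\alpha),E_6(\alpha)$ are algebraically dependent. Then we take for $G$ a fixed nonzero element of $\OK[\E]$ vanishing at $\alpha$. It has bounded degree and size $L^{O(1)}$.

Otherwise, \eqref{eq:assume} shows that $\f(\alpha)$ has transcendence degree at most $s-1$ over $\mathbb L=K(\E(\alpha))$. The $\mathbb L$-span of the numbers $\f(\alpha)^\mu$, $|\mu|\le\ell$, then has dimension $O(\ell^{s-1})$. Fix $\ell$ such that this dimension, say $t$, is smaller than $\binom{\ell+s}s$. After scaling a basis $w_1,\dots,w_t$ of the span, we have
\begin{equation}\label{eq:basis}
\f(\alpha)^\mu=\sum_{i=1}^tp_{\mu,i}(\alpha)\,w_i\qquad(|\mu|\le\ell),
\end{equation}
where the $p_{\mu,i}\in\OK[\E]$ do not depend on $k$.

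Let $\mathcal A$ be the $\OK$-algebra generated by the sections. View $a$ and the entries of $B$ as polynomials in four variables. For $j<k$, set
$$
a_j(z)=\omega^{\delta_0q^j}a\bigl(\alpha^{q^j},\E(z^{q^j})\bigr),\qquad B_j(z)=\omega^{\delta_0q^j}B\bigl(\alpha^{q^j},\E(z^{q^j})\bigr).
$$
The series $a_j$ and the entries of $B_j$ lie in $\mathcal A$. They have degree at most $\delta_0$ and size $e^{O(q^j+k)}$. Hence $a^*=a_{k-1}\cdots a_0$ and the entries of $B^*=B_{k-1}\cdots B_0$ have degree $O(k)$ and size $e^{O(L)}$. By \eqref{eq:cleared} and \eqref{eq:nonzero},
$$
a^*(\alpha)\f(\alpha^L)=B^*(\alpha)\f(\alpha),\qquad a^*(\alpha)\ne0 .
$$
Write $F^\nu=F_1^{\nu_1}\cdots F_s^{\nu_s}$. Combining the last identity with \eqref{eq:basis}, we get
$$
a^*(\alpha)^\ell F^\nu(\alpha)=\sum_{i=1}^tm_{\nu,i}(\alpha)\,w_i\qquad(\nu\in\N^s,\ |\nu|\le\ell),
$$
with $m_{\nu,i}\in\mathcal A$ of degree $O(k)$ and size $e^{O(L)}$.

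The matrix $(m_{\nu,i})$ has more rows than columns, and its dimensions do not depend on $k$. Cramer's rule gives elements $G_\nu\in\mathcal A$, not all zero, of degree $O(k)$ and size $e^{O(L)}$, such that $\sum_\nu G_\nu m_{\nu,i}=0$ for every $i$. The series $G=\sum_\nu G_\nu F^\nu$ vanishes at $\alpha$, and it is nonzero by Lemma \ref{lem:monomials}(b).
\end{proof}

\subsection{End of the proof}
We now show that such a series $G$ cannot exist when $k$ is large. Set
\begin{equation}\label{eq:eps}
c_1=1+\log\bigl(\omega\max(1,\house\alpha)\bigr),\qquad\varepsilon=\min\Bigl(\frac12,\frac{\log(1/|\alpha|)}{4d^2c_1}\Bigr).
\end{equation}

\subsubsection{First step: choice of the degree}
There is an integer $D\in\{\delta,2\delta,\dots,k^2\delta\}$ such that
\begin{equation}\label{eq:folner}
R(D-\delta)\ge(1-\varepsilon)R(D).
\end{equation}
Otherwise we would have $R(k^2\delta)\ge(1-\varepsilon)^{-k^2}$, whereas $R(k^2\delta)=e^{O(k)}$ by Lemma \ref{lem:monomials}(c). Fix such a $D$ and set $V=V(D)$ and $R=R(D)$. Then
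$$D=O(k^3),\qquad R\le L^{O(1)}.$$
The subspace $W=G\cdot V(D-\delta)$ of $V$ has dimension $R'=R(D-\delta)$, because $G\ne0$. Its codimension is thus at most $\varepsilon R$, and all its elements vanish at $\alpha$.

We need equations for $W$ with controlled coefficients. By Lemma \ref{lem:zero2}, the orders of the nonzero elements of $V$ are bounded by an integer $M_1\ge2$ with $\log M_1\le k^{O(1)}$. For $h\in V$, let $v(h)$ be the vector formed by the coefficients of index at most $M_1$ of $\Delta_{M_1}^D\Pi(z^L)^Dh$. The linear map $v$ is injective. Suppose that $h$ is a monomial of degree at most $D$, or the product of $G$ and a monomial of degree at most $D-\delta$. By Lemma \ref{lem:monomials}(d) and \eqref{eq:cauchy}, the entries of $v(h)$ then lie in $\OK$ and have house $e^{O(L)}$.

Choose a basis of $W$ made of such products, and a nonzero $R'\times R'$ minor of the matrix formed by their images under $v$. Bordering this minor with the row $v(h)$ and one further column gives linear forms in $h\in V$ whose common kernel is $W$. We keep $R-R'$ independent ones, say $\lambda_1,\dots,\lambda_{R-R'}$. Their values on monomials lie in $\OK$ and have house at most $(R+1)!\,e^{O(LR)}$. Hence there is an integer $n$ with
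$$\max(R,2d)\le n\le L^{O(1)}$$
such that all these houses are at most $e^n$.

\subsubsection{Second step: construction of the auxiliary function}
Let $h_1,\dots,h_R$ be a basis of $V$ made of monomials, with $h_i\in z^{e_i}K[[z^L]]$ and $0\le e_i<L$. We look for integers $p_{i,j}$, not all zero, such that
\begin{equation}\label{eq:siegel}
\sum_{i=1}^R\sum_{j=1}^np_{i,j}\,\alpha^{Lj-e_i}\lambda_l(h_i)=0\qquad(1\le l\le R-R').
\end{equation}
There are $U=nR$ unknowns and at most $\varepsilon R$ equations. After multiplication by $\omega^{nL}$, the coefficients lie in $\OK$ and have house at most $X=e^{n+(c_1-1)nL}$. For large $k$ we have $\log(c_KUX)\le c_1nL$. Siegel's lemma therefore gives a solution with
\begin{equation}\label{eq:height}
\log\max_{i,j}|p_{i,j}|\le\frac{2d\varepsilon}n\cdot c_1nL=2dc_1\varepsilon L .
\end{equation}
Set
$$
P(z)=\sum_{i,j}p_{i,j}\,z^{Lj-e_i}h_i(z),\qquad\Phi(z)=\Pi(z^L)^DP(z)=\sum_{r\ge0}\varphi_rz^r .
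$$
The series $\Phi$ has three properties.
\begin{itemize}
\item It belongs to $K[[z^L]]$, by the choice of the $e_i$.
\item It is nonzero. Indeed, the $h_i$ are linearly independent over $K$, and $z$ is transcendental over $\cF(F_1,\dots,F_s)$.
\item It vanishes at $\alpha$. Indeed, by \eqref{eq:siegel} the element $\sum p_{i,j}\alpha^{Lj-e_i}h_i$ of $V$ lies in $W$, and its value at $\alpha$ is $P(\alpha)$.
\end{itemize}

Let $r_0=\ord\Phi=\ord P$. By Lemma \ref{lem:zero2}, applied with $nL$ in place of $n$, there is an integer $M\ge\max(r_0,L)$ with $\log M\le k^{O(1)}$. Lemma \ref{lem:monomials}(d) and \eqref{eq:height} give
\begin{equation}\label{eq:norm}
\log\|\Phi\|_M\le2dc_1\varepsilon L+k^{O(1)},\qquad\log\Delta_M^D\le k^{O(1)} .
\end{equation}

\subsubsection{Third step: upper bound for $|\varphi_{r_0}|$}
Put $x=1-1/M$, so that $|\alpha|<x$ for large $k$. Since $\Phi$ is a series in $z^L$ and vanishes at $\alpha$,
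\begin{equation}\label{eq:upper}
|\varphi_{r_0}|\le\sum_{r\ge r_0+L}|\varphi_r|\,|\alpha|^{r-r_0}\le x^{-r_0}\Bigl(\frac{|\alpha|}x\Bigr)^L\|\Phi\|_M\le16\,|\alpha|^L\|\Phi\|_M .
\end{equation}

\subsubsection{Fourth step: lower bound and contradiction}
The number $\Delta_M^D\varphi_{r_0}$ is a nonzero element of $\OK$, so its norm has modulus at least $1$. We bound one of its $d$ conjugates by \eqref{eq:upper} and the others by \eqref{eq:cauchy}. This gives
$$
1\le4^{d+1}\,|\alpha|^L\bigl(\Delta_M^D\|\Phi\|_M\bigr)^d .
$$
By \eqref{eq:norm} and \eqref{eq:eps},
$$
L\log\frac1{|\alpha|}\le2d^2c_1\varepsilon L+k^{O(1)}\le\frac L2\log\frac1{|\alpha|}+k^{O(1)} .
$$
As $L=q^k$, this is false for large $k$. Hence \eqref{eq:assume} cannot hold, and Theorem \ref{thm:systems} is proved.\qed

\section{Proof of Theorem \ref{thm:functions}}\label{sec:functions}

The point is that $\phi$ raises the level of a modular form, which can be seen at the cusp $0$.

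\begin{lem}\label{lem:stable}
Let $\cK_0$ be a finitely generated extension of $\C(z)$ contained in $\cK$. If $\phi(\cK_0)\subset\cK_0$, then $\cK_0=\C(z)$.
\end{lem}

\begin{proof}
Choose $N$ with $\cK_0\subset\cF_N(z)$, and let $u\in\cK_0$. Since $z$ is transcendental over $\cF$, we can write $u$ uniquely as a quotient of coprime polynomials in $z$ over $\cF$, with monic denominator. Applying $\phi^j$ gives the corresponding expression for $\phi^ju$. So each coefficient $b$ of these polynomials satisfies $\phi^jb\in\cF_N$ for all $j\ge0$. It suffices to show that $b\in\C$.

Consider the ring of polynomials in $\tau$ whose coefficients are convergent series in some fractional power of $e^{2\pi i\tau}$. Such a polynomial vanishes only if its coefficients do, because they have a common period. Hence the substitution $\tau\mapsto X$, $e^{2\pi i\tau}\mapsto Y$ embeds the fraction field of this ring in the field of Puiseux series in $Y$ over $\C(X)$.

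View the elements $g\in\cF$ as functions of $\tau$. By \eqref{eq:transform}, the function $g(-1/\tau)$ lies in this fraction field; let $g^*(X,Y)$ be its image. If $g\in\cF_N$, then $g^*\in\C(X)((Y^{1/N^3}))$. Moreover,
$$
(\phi g)^*(X,Y)=g^*(X/q,Y^{1/q}).
$$
So every exponent of $Y$ in $b^*$ belongs to $q^jN^{-3}\Z$ for all $j$, and $b^*\in\C(X)$. Thus $b$ is a rational function of $\tau$. Being periodic, it is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:functions}]
By descent and Lemma \ref{lem:basic}(b), it is enough to prove that $\C(z)[\f]$ and $\cK$ are linearly disjoint over $\C(z)$. Fix $D$, and let $\h$ be a column vector whose $r$ entries form a basis of the $\C(z)$-span of the $\f^\mu$, $|\mu|\le D$. Since $A$ is invertible, we have $\phi\h=H\h$ with $H\in{\rm GL}_r(\C(z))$.

Suppose that the space of row vectors $u\in\cK^r$ with $u\h=0$ is nonzero. Let $U$ be its basis in reduced row echelon form, and let $\cK_0$ be the field generated over $\C(z)$ by the entries of $U$. The rows of $(\phi U)H$ are independent and lie in the same space, so they form a basis of it. Hence $\phi U$ is the reduced row echelon form of $UH^{-1}$, and its entries lie in $\cK_0$. Lemma \ref{lem:stable} gives $\cK_0=\C(z)$. The rows of $U$ are then linear relations over $\C(z)$ between the entries of $\h$, a contradiction.
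\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:final}

Let $\xi_1,\dots,\xi_r\in\mathbf M_{q,\alpha}$. Every nonzero $q$-Mahler function satisfies an equation with $p_0p_m\ne0$ (see \cite{Du93}). Taking a direct sum of companion systems, we find a solution $\f$ of \eqref{eq:system}, with $A\in{\rm GL}_m(\Q(z))$, such that $f_i$ is holomorphic at $\alpha$ and $f_i(\alpha)=\xi_i$ for $i\le r$.

The point $\alpha$ need not be regular, but $\gamma=\alpha^{q^k}$ is regular for some $k$. Iterating the system, we have $\f(z)=T(z)\f(z^{q^k})$ with $T\in{\rm GL}_m(\Q(z))$. Expand both sides as Laurent series at $\alpha$. We see that each $\xi_i$ is a $\Q$-linear combination of the numbers $(\partial^lf_j)(\gamma)$, with $l\le l_0$ for some $l_0$.

Let $\h$ be the vector formed by these series $\partial^lf_j$. We have
$$
q^l\phi(\partial^l\f)=\sum_{i=0}^l\binom li(\partial^{l-i}A)\,\partial^i\f .
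$$
So $\h$ satisfies a block triangular system over $\Q(z)$ for which $\gamma$ is regular. Theorems \ref{thm:systems} and \ref{thm:functions} give
$$
\trdeg_{\Q}\bigl(\E(\gamma),\h(\gamma)\bigr)=3+\trdeg_{\Q(z)}\h\ge3+\trdeg_{\Q}\h(\gamma).
$$
Hence $\E(\gamma)$ has transcendence degree $3$ over $\Q(\h(\gamma))$, and so over its subfield $\Q(\xi_1,\dots,\xi_r)$.

Finally, $\gamma$ and $\beta$ have a common positive power $\gamma'$. By Lemma \ref{lem:basic}(a), the numbers $\E(\gamma')$ are algebraic over both $\Q(\E(\gamma))$ and $\Q(\E(\beta))$. They are algebraically independent by Theorem \ref{thm:systems}. The three fields $\Q(\E(\gamma))$, $\Q(\E(\gamma'))$ and $\Q(\E(\beta))$ therefore have the same algebraic closure. It follows that $E_2(\beta),E_4(\beta),E_6(\beta)$ are algebraically independent over $\Q(\xi_1,\dots,\xi_r)$. As the $\xi_i$ were arbitrary, the theorem is proved.\qed

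\appendix
\section{Modular values and finite automata}\label{app}

A real number is \emph{automatic in base $b$} if its sequence of digits in base $b$ is $q$-automatic for some $q\ge2$; see \cite{AS03}. Irrational algebraic numbers are never automatic \cite{AB07}. Theorem \ref{thm:main} extends this to the numbers that are algebraic over the values of modular forms at $1/b$.

\begin{coro}\label{cor:automatic}
Let $b\ge2$ be an integer and let $\xi$ be an irrational real number that is automatic in base $b$. Then
$$\xi,\quad E_2(1/b),\quad E_4(1/b),\quad E_6(1/b)$$
are algebraically independent. Consequently, $\xi$ is algebraically independent of every transcendental number that is algebraic over $\mathbb Q(\E(1/b))$, and no irrational real number algebraic over this field is automatic in base $b$.
\end{coro}

\begin{proof}
The generating series of a $q$-automatic sequence of integers is a $q$-Mahler function \cite{Co68}, so $\xi\in\mathbf M_{q,1/b}$ for some $q$. The number $\xi$ is transcendental by \cite{AB07}. We conclude by Theorem \ref{thm:main}.
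\end{proof}

Let $p(n)$ be the number of partitions of $n$. We have
$$
\sum_{n\ge1}\sigma_1(n)z^n=\frac{1-E_2}{24},\qquad\Bigl(\sum_{n\ge0}p(n)z^n\Bigr)^{24}=\frac{1728\,z}{E_4^3-E_6^2},\qquad J=\frac{1728\,E_4^3}{E_4^3-E_6^2}.
$$
Hence none of the numbers
$$
\sum_{n\ge1}\frac{\sigma_1(n)}{b^n},\qquad\sum_{n\ge0}\frac{p(n)}{b^n},\qquad J(1/b)
$$
is automatic in base $b$.

The fourth power of $\sum_{n\in\Z}z^{n^2}$ is a modular form, so it is integral over $\Q[E_4,E_6]$. Its values at algebraic points of $\D^\star$ are transcendental \cite{Be97,DNNS}. By Corollary \ref{cor:automatic}, the number $\sum_{n\ge0}b^{-n^2}$ is thus algebraically independent of every irrational number that is automatic in base $b$. This applies in particular to $\sum_{n\ge0}b^{-2^n}$, which settles the example given in the introduction.

\end{document}
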